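\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ft}[1]{\widehat{#1}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Qed}{\hfill$\Box$\medskip}
\newcommand{\sect}[1]{\vskip0.6cm\noindent{\bf #1}\vskip0.4cm}
\newcommand{\step}[1]{\vskip0.3cm\noindent\underline{#1}\vskip0.2cm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{problem}{Problem}

\begin{document}

\title{On distances in dense separated sets and\\ positive definite measures near a cone}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The question studied here goes back to Erd\H os and Falconer. Suppose that
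$N\asymp R^d$ points of a ball of radius $R$ in $\RR^d$ are at least $1$ apart.
How many distances do they determine, if distances closer than $1/R$ are not
told apart? For $d\ge3$ the integer lattice suggests the answer $N^{2/d}$, but
for arbitrary sets the known arguments lose at least a factor $N^\epsilon$.

We prove the sharp bound $cN^{2/d}$ for all $d\ge3$, and the bound $cN/\log N$
in the plane. The norm may be Euclidean, any $\ell^p$ norm with $1<p<\infty$, or
any smooth norm. We also find the exact order of the second moment of the
Euclidean distance measure in every dimension. These results follow from the
solution of an extremal problem: how much mass can a positive and positive
definite measure place near a curved cone? The same estimate gives optimal forms
of Huang's bound for rational points near hypersurfaces and of the
Robert--Sargos inequality.
\end{abstract}

\sect{\S 1 Extremal problems for distances and for positive definite measures}

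Let $d\ge2$. We write $|\cdot|$ for the Euclidean norm and $B_R$ for the closed
Euclidean ball of radius $R$ about the origin. For $R\ge2$ we put
\[
{\cal P}(R):=\{P\subset B_R\subset\RR^d\,:\,|p-p'|\ge1
\text{ for all distinct }p,p'\in P\}.
\]
Such a set has $O(R^d)$ points. We call it {\em dense} if it has at least $cR^d$
points, where $c>0$ is fixed. Large pieces of well-distributed (Delone) sets are
the standard examples. Distances will be measured in a second, arbitrary norm
$\|\cdot\|$.

In 1946 Erd\H os \cite{Er} asked how few distances $N$ points can determine.
For the Euclidean norm, Guth and Katz \cite{GK} obtained $cN/\log N$ in the
plane. Very recently Tidor, Yu and Zakharov \cite{TYZ} obtained $N^{2/3-o(1)}$
in $\RR^3$, and the preprint \cite{OA} gives $c_dN^{2/d}$ for all $d\ge3$.
These theorems apply to all finite sets, but they count distances as different
however close they are. Falconer's continuous problem \cite{Fa} leads to the
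following more demanding question, see \cite{IL,IR2}.

\begin{problem}\label{pr:D}
{\rm (Erd\H os--Falconer problem for dense separated sets).}
Let $D(P,\delta)$ be the largest number of distances $\|p-p'\|$, $p,p'\in P$,
that are pairwise at least $\delta$ apart. How small can $D(P,\delta)$ be for a
dense set $P\in{\cal P}(R)$?
\end{problem}

\begin{remark}
Always $D(P,\delta)=O(R/\delta)$ for $\delta\le1$. The set $\ZZ^d\cap B_R$ has
only $O(R^2)$ Euclidean distances. Hence the critical scale is $\delta=1/R$, and
the most one can hope for is $D(P,1/R)\ge c'R^2$.
\end{remark}

The analytic approach, which starts with Mattila \cite{Ma}, asks for the second
moment of the distribution of distances.

\begin{problem}\label{pr:E}
{\rm (Second moment problem).}
Let $E(P,\delta)$ be the number of quadruples in $P^4$ with $p_1\ne p_2$,
$p_3\ne p_4$ and $\big|\|p_1-p_2\|-\|p_3-p_4\|\big|\le\delta$. How large can
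$E(P,\delta)$ be for $P\in{\cal P}(R)$?
\end{problem}

For lattices, Iosevich and Rudnev \cite{IR1} obtained essentially sharp second
moment bounds for smooth curved norms and $d\ge3$. They took up general
well-distributed sets in \cite{IR2}, where the problem remained open. In the
Euclidean plane, Guth, Solomon and Wang \cite[Theorem 1.4]{GSW} proved
$D(P,1/R)\ge c_\epsilon R^{2-\epsilon}$. In any dimension, results on Falconer's
problem yield lower bounds for $D$ by an argument of Iosevich and \L aba
\cite{IL}. That argument loses a factor $R^\epsilon$ even if Falconer's
conjecture is used in full. Its most recent form, due to Burstein, Iosevich and
Yavicoli \cite[\S13]{BIY}, recovers the planar bound of \cite{GSW} for a wider
class of sets.

We connect both problems to a third one. Put $e(t):=e^{2\pi it}$ and
$\ft f(\xi):=\int f(v)e(-\inner v\xi)\,dv$. Let ${\cal D}_n$ be the class of
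positive measures $\gamma$ on $\RR^n$ such that $\ft\gamma$ is also a positive
measure, and such that $\gamma(B)\le1$ and $\ft\gamma(B)\le1$ for every ball $B$
of radius $1$.

By a {\em curved cone} we mean a $C^\infty$ hypersurface
$\Gamma\subset\RR^n\setminus\{0\}$ that is invariant under positive dilations
and has $n-2$ nonzero principal curvatures at each point. A {\em compact piece}
$\Gamma_0$ of $\Gamma$ is the cone over a compact subset of $\Gamma$. We put
\[
\Gamma_0(R,\delta):=\{v\in\RR^n\,:\,|v|\le R,\ \dist(v,\Gamma_0)\le\delta\}.
\]

\begin{problem}\label{pr:M}
{\rm (Extremal problem for positive definite measures near a cone).}
Determine the order of magnitude of
\[
{\cal M}(\Gamma_0,R,\delta):=\sup_{\gamma\in{\cal D}_n}
\gamma\big(\Gamma_0(R,\delta)\big).
\]
\end{problem}

\begin{remark}
A multiple of Lebesgue measure belongs to ${\cal D}_n$. So ${\cal M}$ is at
least of order $\delta R^{n-1}$ if $\Gamma_0$ has interior points in $\Gamma$.
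\end{remark}

In this note we solve all three problems down to the critical scale
$\delta=1/R$, for $d\ge3$ and $n\ge5$. In the plane we solve the Euclidean case
of Problem \ref{pr:E}. We solve the planar Problem \ref{pr:D} for
$\delta\ge(\log R)/R$; below that scale a factor $\sqrt{\log R}$ remains
undecided, see \S7. We make no claim about finite sets that are not separated.

Our setting resembles that of Kolountzakis and R\'ev\'esz \cite{KR} for
the pointwise Tur\'an problem. They pair a positive definite function with a
discrete positive definite measure, and observe that the resulting question
depends on a single real variable. We also work with a discrete positive
definite measure, the one carried by $P-P$, and we control it with their
triangle function. Our single variable is the signed distance from the cone.

The main idea is to pass back and forth between a surface and its dual, using
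positivity on each side. For lattices this was done by Poisson summation in the
work of Iosevich, Sawyer and Seeger \cite{ISS}, Iosevich and Rudnev \cite{IR1},
Robert and Sargos \cite{RS}, and Huang \cite{Hu}. We add two observations. The
lattice is not needed, since any measure of ${\cal D}_n$ will do. Also, the
iteration, which loses a constant at every step, can be replaced by one
differential inequality which loses nothing.

\sect{\S 2 Preliminaries. Formulation of the results}

We write $A\lesssim B$ for $A\le CB$. The constant may depend on the dimension,
the cone, the norm and the auxiliary functions fixed below. It never depends on
$\gamma$, $P$, $R$, $S$ or $\delta$.

If $\gamma\in{\cal D}_n$, then $\gamma$ and $\ft\gamma$ are real, hence even.
Thus the Fourier transform of $\ft\gamma$ is $\gamma$, and
$\int K\,d\gamma=\int\ft K\,d\ft\gamma$ for all Schwartz functions $K$. The
image of $\gamma$ under a fixed invertible linear map lies in ${\cal D}_n$ after
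multiplication by a fixed constant. Also $\gamma\otimes\gamma\in{\cal D}_{2n}$.

\begin{lemma}\label{l:P}
There is $c_d>0$ such that for every $P\in{\cal P}(R)$ the measure
\[
\gamma_P:=c_dR^{-d}\sum_{p,p'\in P}\delta_{p-p'}
\]
belongs to ${\cal D}_d$.
\end{lemma}

\noindent{\bf Proof.}
For fixed $p$, only $O(1)$ differences $p-p'$ lie in a given unit ball. As
$\#P\lesssim R^d$, this bounds $\gamma_P$ on unit balls. The transform
$\ft{\gamma_P}$ has density $c_dR^{-d}|\sum_pe(\inner p\xi)|^2\ge0$.

Take the triangle function
$\Delta:=|B_{1/2}|^{-1}\,{\bf 1}_{B_{1/2}}*{\bf 1}_{B_{1/2}}$. It equals $1$ at
the origin and vanishes for $|x|\ge1$. Hence for each $\eta\in\RR^d$
\[
\int\ft\Delta(\xi-\eta)\Big|\sum_{p\in P}e(\inner p\xi)\Big|^2d\xi
=\sum_{p,p'\in P}\Delta(p-p')\,e(\inner{p-p'}\eta)=\#P .
\]
Since $\ft\Delta\ge0$ everywhere and $\ft\Delta\gtrsim1$ on $B_{1/4}$, this
bounds $\ft{\gamma_P}$ on unit balls. \Qed

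We call $\Gamma_0$ {\em exceptional} if $n=4$ and the two nonzero principal
curvatures have opposite signs at some point of $\Gamma_0$.

\begin{theorem}\label{th:cone}
Let $n\ge4$, and let $\Gamma_0$ be a compact piece of a curved cone in $\RR^n$.
For $R\ge1$ and $1/R\le\delta\le1$ we have
\[
{\cal M}(\Gamma_0,R,\delta)\lesssim
\begin{cases}
\delta R^{n-1}&\text{if $\Gamma_0$ is not exceptional,}\\
\delta R^3+R^2\log(2/\delta)&\text{if $\Gamma_0$ is exceptional.}
\end{cases}
\]
\end{theorem}

A point of the unit sphere of $\|\cdot\|$ is called {\em curved} if near this
point the sphere is a $C^\infty$ hypersurface with nonzero Gaussian curvature.
For a subset $\Sigma$ of the sphere put $C(\Sigma):=\{sx:s>0,\ x\in\Sigma\}$.
Let $E_\Sigma(P,\delta)$ count those quadruples of Problem \ref{pr:E} for which
$p_1-p_2$ and $p_3-p_4$ lie in $C(\Sigma)$. If $\Sigma$ is the whole sphere,
then $E_\Sigma=E$.

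\begin{theorem}\label{th:E}
Let $\Sigma$ be a compact set of curved points. For $P\in{\cal P}(R)$ and
$1/R\le\delta\le1$ we have
\[
E_\Sigma(P,\delta)\lesssim
\begin{cases}
\delta R^{4d-1}&\text{if }d\ge3,\\
\delta R^7+R^6\log(2/\delta)&\text{if }d=2.
\end{cases}
\]
\end{theorem}

\begin{theorem}\label{th:D}
Suppose that the unit sphere of $\|\cdot\|$ has at least one curved point. For
every $c>0$ there are $c'>0$ and $R_0$ with the following property. If
$R\ge R_0$, $P\in{\cal P}(R)$ and $\#P\ge cR^d$, then
\[
D(P,\delta)\ge c'R/\delta
\]
for $1/R\le\delta\le1$ if $d\ge3$, and for $(\log R)/R\le\delta\le1$ if $d=2$.
In particular, $D(P,1/R)\ge c'R^2$ if $d\ge3$, and $D(P,1/R)\ge c'R^2/\log R$ if
$d=2$.
\end{theorem}

\begin{remark}
If the unit sphere is $C^\infty$, then its points of largest Euclidean length
are curved. On the $\ell^p$ sphere, $1<p<\infty$, every point with nonzero
coordinates is curved. So Theorem \ref{th:D} covers all these norms.
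\end{remark}

\sect{\S 3 Proof of Theorem \ref{th:cone}}

Put $m:=n-2$ and $\nu:=m/2$, so that $n=2\nu+2$. Write the points of $\RR^n$ as
$v=(q,a,u)\in\RR\times\RR^m\times\RR$.

\step{Reduction to a graph}

Given $v_0\in\Gamma_0$, choose linear coordinates in which $v_0=(1,0,0)$ and the
tangent hyperplane at $v_0$ is $\{u=0\}$. Near the ray through $v_0$ the cone
has an equation $u=qg(a/q)$, where $g$ is smooth on a small open ball $U$ about
the origin of $\RR^m$. The second fundamental form at $v_0$ is a nonzero
multiple of $0\oplus g''(0)$, so $g''(0)$ is invertible. Shrinking $U$, we may
assume that $\nabla g$ is a diffeomorphism of $U$ onto an open set $U^*$.

Let $\sigma$ be the number of positive minus the number of negative eigenvalues
of $g''$. The case $m=2$, $\sigma=0$ occurs only for exceptional $\Gamma_0$. Put
$L(S):=\log2S$ in this case, and $L(S):=1$ otherwise.

Fix $W\in C_c^\infty(U)$ with $W\ge0$ and $W=1$ near the origin, and put
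\[
t=t(v):=u-qg(a/q).
\]
On $\supp W$ the function $g$ agrees with a compactly supported smooth function.
Therefore $t$ is Lipschitz on $\{q>0,\ a/q\in\supp W\}$.

By compactness, finitely many such charts suffice for $\Gamma_0$, in the
following sense. Apart from a fixed bounded set, each point of
$\Gamma_0(R,\delta)$ lies in one of the sets
\begin{equation}\label{X}
X:=\{v\,:\,2\le q\le CR,\ W(a/q)=1,\ |t|\le C\delta\}.
\end{equation}
The bounded set has mass $O(1)$. So we fix one chart and one
$\gamma\in{\cal D}_n$, and we estimate $\gamma(X)$.

The set where $j\le q<j+1$, $a/q\in\supp W$ and $l\le t<l+1$ is covered by
$O(j^m)$ unit balls. Summing over $j\ge1$ and $l\in\ZZ$ gives the trivial bound
\begin{equation}\label{triv}
\int_{q\ge1,\ a/q\in\supp W}\frac{q^\beta e^{-q/R}}{1+t^2}\,d\gamma
\lesssim R^{\beta+m+1}\qquad(R\ge1)
\end{equation}
for each fixed $\beta>-m-1$.

\step{The dual cone}

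For $x\in U$ and $y=\nabla g(x)$ define
\[
g^*(y):=\inner xy-g(x),\qquad W^*(y):=W(x)\,|\det g''(x)|^{-1/2},
\]
and put $W^*=0$ outside $U^*$. Then $\nabla g^*=(\nabla g)^{-1}$ and
$(g^*)''(y)=g''(x)^{-1}$. Hence $g^{**}=g$, $W^{**}=W$, and $g^*$ has the same
$\sigma$ as $g$.

We use the method of stationary phase in the following form
\cite[Theorems 7.7.1, 7.7.5 and 7.7.6]{Ho}. With $\omega:=e^{-i\pi\sigma/4}$,
\begin{equation}\label{sp}
\int W(x)\,e\big(\lambda(\inner xy-g(x))\big)\,dx
=\omega\lambda^{-\nu}W^*(y)\,e(\lambda g^*(y))+O(\lambda^{-\nu-1}),
\end{equation}
uniformly for $\lambda\ge1$ and for $y$ in any fixed bounded set.

Let $\gamma^*$ be the image of $\ft\gamma$ under the orthogonal involution
$(q,a,u)\mapsto(u,-a,q)$. Then $\gamma^*\in{\cal D}_n$ and
$\gamma^{**}=\gamma$. Writing $v^*=(q^*,a^*,u^*)$, we have for Schwartz
functions $K$
\begin{equation}\label{pars}
\int K\,d\gamma=\int\widetilde K\,d\gamma^*,\qquad
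\widetilde K(v^*):=\int K(v)\,e\big(-qu^*-uq^*+\inner a{a^*}\big)\,dv.
\end{equation}
We put $t^*:=u^*-q^*g^*(a^*/q^*)$. The passage from $(g,W,\gamma)$ to
$(g^*,W^*,\gamma^*)$ is an involution. Everything proved below therefore remains
true when starred and unstarred objects are exchanged.

\step{Passing to one variable}

Fix a smooth function $\chi$ with $0\le\chi\le1$, $\chi=0$ on $(-\infty,1]$ and
$\chi=1$ on $[2,\infty)$. Put $z(\tau):=(1-2\pi i\tau)^{-1}$. Then
$\Re z=|z|^2$, and
\begin{equation}\label{lap}
\int_0^\infty e^{-s/S}e(st)\,ds=Sz(St),\qquad
\int_0^\infty\frac sS\,e^{-s/S}e(st)\,ds=Sz(St)^2.
\end{equation}
Define the positive measure $d\rho:=\chi(q)q^{-\nu}W(a/q)\,d\gamma$, and for
$R,S\ge1$ the function
\[
H(R,S):=\int e^{-q/R}\,S\,|z(St)|^2\,d\rho .
\]
Thus we project $e^{-q/R}\rho$ to the $t$-axis and test it against a Poisson
kernel of width about $1/S$. Define $\rho^*$ and $H^*$ in the same way from the
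starred objects. By \eqref{triv} these integrals converge and may be
differentiated in $R$ and $S$.

\begin{lemma}\label{l:der}
For all $R,S\ge1$ we have
\begin{equation}\label{dS}
S\,\partial_SH(R,S)=\int e^{-q/R}\,S\,\Re\big(z(St)^2\big)\,d\rho ,
\end{equation}
and for $1\le S\le R$ we have
\begin{equation}\label{dR}
R\,\partial_RH(R,S)=\int e^{-q^*/S}\,R\,\Re\big(\overline\omega\,z(Rt^*)^2\big)\,d\rho^*
+O(R^{\nu+1}).
\end{equation}
\end{lemma}

\noindent{\bf Proof.}
Formula \eqref{dS} follows from \eqref{lap} and $|z|^2=\Re z$. For \eqref{dR},
put $b(q):=\chi(q)q^{-\nu}(q/R)e^{-q/R}$. Then
\[
R\,\partial_RH=\Re\int b(q)W(a/q)\int_0^\infty e^{-s/S}e(st)\,ds\,d\gamma(v).
\]
Insert $1=(1-\chi(s))+\chi(s)$ into the inner integral. Two integrations by
parts give
\[
\int_0^2(1-\chi(s))e^{-s/S}\cos(2\pi st)\,ds=O\big((1+t^2)^{-1}\big),
\]
uniformly in $S\ge1$. By \eqref{triv} with $\beta=1-\nu$, this part contributes
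$O(R^{\nu+1})$.

The other part is $\Re\int K\,d\gamma$, where
\[
K(v):=b(q)W(a/q)\int\chi(s)e^{-s/S}e(st(v))\,ds
\]
is a Schwartz function. We apply \eqref{pars}. Fourier inversion in $u$ gives
$\widetilde K(v^*)=\chi(q^*)e^{-q^*/S}J(v^*)$, where
\[
J(v^*):=\iint b(q)W(a/q)\,e(\psi)\,da\,dq,\qquad
\psi:=-q^*qg(a/q)+\inner a{a^*}-qu^*.
\]
Only $q^*\ge1$ matters. With a large constant $C_0$ we split this half-space
into the near region ${\cal N}$, where $|v^*|\le C_0q^*$, and the far region
${\cal F}$, where $|v^*|>C_0q^*$.

In ${\cal F}$ the gradient of $\psi$ with respect to $(q,a)$ is
$(-u^*,a^*)+O(q^*)$, so it has length at least $|v^*|/2$. On the support of the
amplitude we have $q\ge1$, $|a|\lesssim q$ and
\[
|\partial^\alpha\psi|\lesssim|v^*|\,q^{1-|\alpha|}\quad(|\alpha|\ge1),\qquad
\big|\partial^\alpha\big(b(q)W(a/q)\big)\big|\lesssim q^{-\nu-|\alpha|},
\]
uniformly in $R$. Each integration by parts thus gains a factor $(|v^*|q)^{-1}$.
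After $n+1$ of them we get $J(v^*)=O(|v^*|^{-n-1})$. Hence ${\cal F}$
contributes $O(1)$ to $\int\widetilde K\,d\gamma^*$.

In ${\cal N}$ the vector $y:=a^*/q^*$ is bounded. We substitute $a=qx$ and apply
\eqref{sp} with $\lambda=qq^*$. Since $m=2\nu$, the powers of $q$ cancel in the
main term, and
\[
J(v^*)=\omega\,(q^*)^{-\nu}W^*(y)\int\chi(q)\frac qR\,e^{-q/R}e(-qt^*)\,dq
+O\Big((q^*)^{-\nu-1}\int_0^\infty e^{-q/R}\,\frac{dq}R\Big).
\]
Replacing $\chi$ by the indicator function of $(0,\infty)$ changes the first
integral by $O(1/R)$. So \eqref{lap} gives
\begin{equation}\label{J}
J(v^*)=\omega\,(q^*)^{-\nu}W^*(y)\,R\,\overline{z(Rt^*)}^{\,2}
+O\big((q^*)^{-\nu-1}+(q^*)^{-\nu}R^{-1}\big).
\end{equation}
The part of ${\cal N}$ with $j\le q^*<j+1$ has $\gamma^*$-mass $O(j^{n-1})$.
Hence the error term of \eqref{J} contributes
\[
O\big(S^{n-\nu-1}+S^{n-\nu}R^{-1}\big)
=O\big(S^{\nu+1}+S^{\nu+2}R^{-1}\big)=O(R^{\nu+1}).
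\]

The real part of the main term of \eqref{J} produces the integral in \eqref{dR},
restricted to ${\cal N}$. It remains to extend this integral over ${\cal F}$. If
$C_0$ is large, then $|t^*|\ge1$ on ${\cal F}\cap\supp\rho^*$, and there
$R|z(Rt^*)|^2\lesssim R^{-1}(1+(t^*)^2)^{-1}$. By the starred form of
\eqref{triv}, the extension costs $O(S^{\nu+1}/R)$. \Qed

\step{The differential inequality}

Put $h(R):=H(R,R)+H^*(R,R)$. We add \eqref{dS}, \eqref{dR} and their starred
forms at $S=R$. This gives
\begin{align*}
Rh'(R)={}&\int e^{-q/R}R\,\Re\big((1+\overline\omega)z(Rt)^2\big)\,d\rho\\
&+\int e^{-q^*/R}R\,\Re\big((1+\overline\omega)z(Rt^*)^2\big)\,d\rho^*
+O(R^{\nu+1}).
\end{align*}
Both $\rho$ and $\rho^*$ are positive. Therefore
\begin{equation}\label{ode}
Rh'(R)\le\kappa\,h(R)+CR^{\nu+1},\qquad
\kappa:=|1+\omega|=2|\cos(\pi\sigma/8)|.
\end{equation}
Equivalently, $(R^{-\kappa}h)'\le CR^{\nu-\kappa}$. Also $h(1)\lesssim1$ by
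\eqref{triv}.

If $m\ge3$, then $\kappa\le2<\nu+1$. If $m=2$ and $\sigma=\pm2$, then
$\kappa=\sqrt2<\nu+1$. If $m=2$ and $\sigma=0$, then $\kappa=2=\nu+1$. In all
cases integration yields
\begin{equation}\label{diag}
H(R,R)+H^*(R,R)\lesssim R^{\nu+1}L(R)\qquad(R\ge1).
\end{equation}

\step{Conclusion}

Let $1\le S\le R$. By the starred form of \eqref{dS}, the quotient of $H^*$ by
its second argument is nonincreasing in that argument. With \eqref{diag} this
gives
\[
H^*(S,R)\le\frac RS\,H^*(S,S)\lesssim RS^\nu L(S).
\]
The integral in \eqref{dR} is at most $H^*(S,R)$. Hence
$\partial_RH(R,S)\le C\big(S^\nu L(S)+R^\nu\big)$. We integrate in the first
variable from $S$ to $R$ and use \eqref{diag} again, obtaining
\[
H(R,S)\lesssim RS^\nu L(S)+R^{\nu+1}.
\]

Now take $S=1/\delta$. On the set \eqref{X} we have
$\chi(q)q^{-\nu}W(a/q)e^{-q/R}S|z(St)|^2\gtrsim R^{-\nu}S$. Consequently
\[
\gamma(X)\lesssim R^{\nu+1}S^{\nu-1}L(S)+\delta R^{n-1}.
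\]
If $L=1$, the first term is at most the second, because $S\le R$. Otherwise
$\nu=1$, and the first term is $R^2\log(2/\delta)$. \Qed

\sect{\S 4 Applications of Theorem \ref{th:cone}}

By Poisson summation, a multiple of the counting measure of $\ZZ^n$ belongs to
${\cal D}_n$. Already this case of Theorem \ref{th:cone} improves known results.

Let $m\ge2$, and let $g$ be smooth with $\det g''\ne0$ on a neighbourhood of a
compact set $U_0\subset\RR^m$. Denote by $N(Q,\delta)$ the number of pairs
$(q,a)\in\ZZ\times\ZZ^m$ with $1\le q\le Q$, $a/q\in U_0$ and
$\dist(qg(a/q),\ZZ)\le\delta$. Huang \cite{Hu} proved that
\[
N(Q,\delta)\lesssim\delta Q^{m+1}+Q^m{\cal E}(Q),
\]
where ${\cal E}(Q)$ is a power of $\log Q$ for $m\ge3$, and
${\cal E}(Q)=\exp(C\sqrt{\log Q})$ for $m=2$.

\begin{corollary}\label{c:Huang}
For $Q\ge2$ and $0\le\delta\le1/2$ we have
$N(Q,\delta)\lesssim\delta Q^{m+1}+Q^m$, unless $m=2$ and $\det g''<0$ somewhere
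on $U_0$. In that case $N(Q,\delta)\lesssim\delta Q^3+Q^2\log Q$.
\end{corollary}

\noindent{\bf Proof.}
The cone $u=qg(a/q)$ is curved. Let $\Gamma_0$ be its piece over $U_0$. Each
pair counted by $N(Q,\delta)$ gives an integer point $(q,a,u)$ of
$\Gamma_0(CQ,\delta)$. Apply Theorem \ref{th:cone} with $\max(\delta,1/Q)$ in
place of $\delta$. \Qed

The next estimate was proved by Robert and Sargos \cite{RS} with the bound
$N^\epsilon(\eta N^4+N^2)$.

\begin{corollary}\label{c:RS}
Let $\alpha\ne0,1$ be real, $N\ge2$ and $\eta\ge0$. The number of integer points
of $[N,2N]^4$ with
$|n_1^\alpha+n_2^\alpha-n_3^\alpha-n_4^\alpha|\le\eta N^\alpha$ is
$O_\alpha(\eta N^4+N^2\log N)$.
\end{corollary}

\noindent{\bf Proof.}
Put $F(v):=v_1^\alpha+v_2^\alpha-v_3^\alpha-v_4^\alpha$ on the positive orthant.
The Hessian $F''(v)$ is invertible, and $F''(v)v=(\alpha-1)\nabla F(v)$. So at a
point $v$ of $\Gamma:=\{F=0\}$, the tangent hyperplane is the
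$F''(v)$-orthogonal complement of $v$. On this hyperplane the radical of
$F''(v)$ is $\RR v$. Hence $\Gamma$ is curved.

Let $\Gamma_0$ be the cone over $\Gamma\cap[1/2,3]^4$. If $\eta N$ is below a
small constant, then the points to be counted lie in $\Gamma_0(4N,C\eta N)$. We
apply Theorem \ref{th:cone} with $\delta=\max(C\eta N,1/N)$. Otherwise there are
$O(\eta N)$ choices of $n_4$ for each $(n_1,n_2,n_3)$. \Qed

\sect{\S 5 Proofs of Theorems \ref{th:E} and \ref{th:D}}

\step{The second moment}

Put $F(x,y):=\|x\|-\|y\|$. Let $\Gamma\subset\RR^{2d}$ consist of the zeros
$(x,y)$ of $F$ for which $x$ and $y$ are positive multiples of curved points. We
claim that $\Gamma$ is a curved cone.

At such an $x$ the Hessian of the norm has kernel $\RR x$. Hence $F''(x,y)$ has
rank $2d-2$, and its kernel contains $(x,0)$. The derivative of $F$ in the
direction $(x,0)$ is $\|x\|\ne0$. So $\Gamma$ is a smooth hypersurface, and
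$(x,0)$ is transversal to it. It follows that the restriction of $F''$ to the
tangent hyperplane still has rank $2d-2$. This proves the claim.

Let $\Gamma_0$ be the compact piece $\Gamma\cap(C(\Sigma)\times C(\Sigma))$. If
$x,y\in C(\Sigma)$ and $|F(x,y)|\le\delta$, then $(x,\|x\|y/\|y\|)$ lies in
$\Gamma_0$ and is within $C\delta$ of $(x,y)$. Therefore
\[
E_\Sigma(P,\delta)\lesssim
R^{2d}\,(\gamma_P\otimes\gamma_P)\big(\Gamma_0(4R,C\delta)\big),
\]
where we may take $C\ge1$. By Lemma \ref{l:P},
$\gamma_P\otimes\gamma_P\in{\cal D}_{2d}$. If $C\delta\le1$, then Theorem
\ref{th:cone} with $n=2d$ gives the stated bound. If $C\delta>1$, we simply
cover $\Gamma_0(4R,C\delta)$ by $O(R^{2d-1})$ unit balls. This proves Theorem
\ref{th:E}. \Qed

\step{Separated distances}

Let $T$ be the number of ordered pairs in $P$ with $p-p'\in C(\Sigma)$. Divide
the line into half-open intervals of length $\delta$, and sort these pairs by
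the interval containing $\|p-p'\|$. By the Cauchy--Schwarz inequality, at least
$T^2/E_\Sigma(P,\delta)$ intervals are occupied. Keeping either the even or the
odd ones, we get
\begin{equation}\label{CS}
D(P,\delta)\ge\frac{T^2}{2E_\Sigma(P,\delta)}.
\end{equation}

The curved points form an open subset of the sphere. So we can choose a compact
set $\Sigma$ of curved points such that $C(\Sigma)$ contains all nonzero vectors
making a small enough angle with some fixed vector $\theta$. We show that $T$ is
large.

Partition $\theta^\perp$ into cubes of side $\epsilon R$, where
$1/R\le\epsilon\le1$. This divides $B_R$ into $O(\epsilon^{1-d})$ tubes parallel
to $\theta$. By the Cauchy--Schwarz inequality, at least
$c_1c^2\epsilon^{d-1}R^{2d}$ ordered pairs lie in a common tube. If the
difference of such a pair is not in $\pm C(\Sigma)$, then it has length
$O(\epsilon R)$. There are at most $C_1\epsilon^dR^{2d}$ pairs of that kind.
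Here $c_1$ and $C_1$ depend only on $d$ and $\Sigma$.

Fix $\epsilon\le c_1c^2/(2C_1)$, and let $R_0\ge1/\epsilon$. Then
$T\ge\frac14c_1c^2\epsilon^{d-1}R^{2d}$. In the ranges of $\delta$ allowed in
Theorem \ref{th:D}, Theorem \ref{th:E} gives
$E_\Sigma(P,\delta)\lesssim\delta R^{4d-1}$, also for $d=2$. Now \eqref{CS}
proves Theorem \ref{th:D}. \Qed

\sect{\S 6 Applications of Theorem \ref{th:D} and further connections}

Falconer \cite{Fa} built sets of dimension less than $d/2$ with null distance
set from neighbourhoods of rescaled lattices. The critical radius in his
construction is $R^{-2}$. At that radius no dense separated set produces a small
distance set.

\begin{corollary}
Let $d\ge3$, and let the norm and $P$ be as in Theorem \ref{th:D}. Let $A$ be
the union of the balls of radius $R^{-2}$ about the points of $R^{-1}P$. Then
the Lebesgue measure of $\{\|x-y\|:x,y\in A\}$ is bounded below independently of
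$R$ and $P$.
\end{corollary}

\noindent{\bf Proof.}
The centres determine at least $c'R^2$ distances that are $R^{-2}$ apart. Moving
one endpoint inside its ball extends each of them to an interval of length
$\gtrsim R^{-2}$. \Qed

For lattices, the special role of signature $(2,2)$ is familiar from the work of
Eskin, Margulis and Mozes \cite{EMM}. The corresponding upper bounds hold for
the differences of any separated set.

\begin{corollary}
Let $F$ be a nondegenerate indefinite quadratic form on $\RR^d$, $d\ge4$, and
let $P\in{\cal P}(R)$. The number of pairs in $P$ with $|F(p-p')|\le1$ is
$O_F(R^{2d-2})$, unless $F$ has signature $(2,2)$. In that case it is
$O_F(R^6\log R)$.
\end{corollary}

\noindent{\bf Proof.}
The cone $\{F=0\}\setminus\{0\}$ is curved, and it is exceptional only for
signature $(2,2)$. For large $r$, the points with $r/2\le|v|\le r$ and
$|F(v)|\le1$ are within $O(1/r)$ of it. Apply Theorem \ref{th:cone} to
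$\gamma_P$, sum over dyadic $r\lesssim R$, and multiply by $R^d$. \Qed

\sect{\S 7 Extremal orders in some special cases}

By \eqref{CS} and the trivial bound $D\lesssim R/\delta$, the terms $R/\delta$
and $\delta R^{4d-1}$ in our theorems cannot be improved. For the Euclidean norm
we can also treat all smaller $\delta$.

\begin{proposition}
Let $\|\cdot\|$ be the Euclidean norm, let $0<\delta\le1$, and let $R$ be large.
Then
\[
\max_{P\in{\cal P}(R)}E(P,\delta)\asymp
\begin{cases}
\delta R^{4d-1}+R^{4d-2}&\text{if }d\ge3,\\
\delta R^7+R^6\log R&\text{if }d=2.
\end{cases}
\]
If $d\ge3$ and $c>0$ is fixed and small, then the minimum of $D(P,\delta)$ over
dense $P\in{\cal P}(R)$ has order $\min(R/\delta,R^2)$.
\end{proposition}

\noindent{\bf Proof.}
The upper bounds for $E$ and the lower bound for $D$ follow from Theorems
\ref{th:E} and \ref{th:D}, by monotonicity in $\delta$.

For the converse take $P=\ZZ^d\cap B_R$. Its squared distances are integers not
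exceeding $4R^2$. So $D(P,\delta)\lesssim\min(R/\delta,R^2)$, and \eqref{CS}
gives $E(P,\delta)\gtrsim\delta R^{4d-1}+R^{4d-2}$.

If $d=2$, each integer vector of length at most $R/2$ is a difference in
$\gtrsim R^2$ ways. Let $r(k)$ be the number of representations of $k$ as a sum
of two squares. Ramanujan's formula $\sum_{k\le x}r(k)^2\sim4x\log x$ then gives
$E(P,\delta)\gtrsim R^4\sum_{1\le k\le R^2/4}r(k)^2\gtrsim R^6\log R$. \Qed

In particular, the logarithm in Theorem \ref{th:cone} is needed. Corollary
\ref{c:Huang} is sharp as well. The classical asymptotics for integer points on
quadrics (see \cite{HB}) give $N(Q,0)\asymp Q^m$ for $g(x)=|x|^2$, and
$N(Q,0)\asymp Q^2\log Q$ for $g(x)=x_1x_2$ with $m=2$, when $U_0$ is a ball.

\begin{remark}
Some curvature is necessary in Theorem \ref{th:D}, since $\ZZ^d\cap B_R$ has
only $O(R)$ distances in the maximum norm. In the Euclidean plane the lattice
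has $\asymp R^2/\sqrt{\log R}$ distances, by Landau's theorem. Thus the least
value of $D(P,1/R)$ lies between the orders $R^2/\log R$ and
$R^2/\sqrt{\log R}$. The proposition shows that \eqref{CS}, applied to all
pairs, cannot close this gap.
\end{remark}

\end{document}
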